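\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{center}
{\LARGE\bfseries The non-uniqueness phase of interlacement and\\[2mm] free field percolation on a hyperbolic group}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{quote}
We prove Ancona inequalities for the connection probabilities of the vacant set of random interlacements, and of the level sets of the Gaussian free field, on every Cayley graph of a non-elementary hyperbolic group. They hold up to and slightly beyond the critical point, and imply that both models have a phase with infinitely many infinite clusters. As an application, we show that the critical exponents of the vacant set take their mean-field values.
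\end{quote}

\section{Introduction and statement of main results}

Benjamini and Schramm conjectured in \cite{BS} that Bernoulli percolation on a nonamenable transitive graph has an interval of parameters with infinitely many infinite clusters. Lalley (\cite{La}) obtained early results for Fuchsian groups, and Hutchcroft (\cite{H1}) proved the conjecture, together with mean-field critical behaviour, for Gromov hyperbolic graphs. A proof for bond percolation on all nonamenable quasi-transitive graphs has been given in the recent preprint \cite{OA}. These results concern independent percolation.

The same questions arise for the two standard percolation models with long-range dependence, the vacant set of random interlacements (\cite{Sz1,Te}) and the level sets of the Gaussian free field (\cite{BLM,RS}). Their phase transitions on $\mathbb Z^d$ are sharp (\cite{DGRS,DGRST}), and Mu and Sapozhnikov (\cite{MS}) showed that the vacant set has at most one infinite cluster on every transient amenable transitive graph. On regular trees, both models reduce to branching processes and are well understood (\cite{Te,Sz2,AC,CL}). On general nonamenable transitive graphs, Teixeira and Tykesson (\cite{TT}) proved that the interlacement set is disconnected at low intensity, but this does not determine the number of infinite clusters of its complement. There are three obstacles to transferring the independent theory. The covariances are comparable to the Green function and hence are not summable, the van den Berg--Kesten inequality is false, and the vacant set does not have finite energy.

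On a hyperbolic group, there is a different source of upper bounds. Ancona (\cite{An}) proved that the Green function is multiplicative along geodesics up to a constant, and Gou\"ezel and Lalley (\cite{GL,Go}) extended this to the spectral radius by estimating the weight of paths which cross suitable barriers. The aim of this article is to prove such an inequality for the connection probabilities of both models, and to settle the question of non-uniqueness on hyperbolic groups with it.

\medskip
Throughout, $\Gamma$ is a non-elementary word hyperbolic group with identity $e$. We identify it with its Cayley graph for an arbitrary finite symmetric generating set, and write $G$ for the Green function of the simple random walk. We consider the following decreasing families of random sets $\omega_t\subset\Gamma$, whose elements are called open (see Section \ref{sec:models} for details).
\begin{itemize}
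\item[(RI)] For $t>0$, $\omega_t$ is the vacant set of random interlacements at level $t$. That is, $\Pp(F\subset\omega_t)=e^{-t\capa(F)}$ for each finite set $F$.
\item[(GFF)] For $t\in\mathbb R$, $\omega_t=\{x:\varphi_x\ge t\}$, where $\varphi$ is the centred Gaussian field with covariance $G$.
\end{itemize}
We write $\Pp_t$ for probabilities which refer to $\omega_t$, $x\con y$ if $x$ and $y$ are joined by a path of open vertices, and $K=\{x:e\con x\}$. Set
\[
\tau_t(x,y):=\Pp_t(x\con y),\quad \chi(t):=\E_t|K|,\quad \theta(t):=\Pp_t(|K|=\infty),\quad t_c:=\sup\{t:\theta(t)>0\}.
\]
In particular, the supercritical phase is $t<t_c$. Our first result states that $\tau_t$ is almost multiplicative along geodesics in a range of parameters which reaches into this phase.

\begin{maintheorem}\label{thm:A}
For each of the two models there exists $t_1<t_c$ with the following property. For every $T>t_c$ there is $C$ such that, for all $t\in[t_1,T]$, all $x,y\in\Gamma$ and all $z$ on a geodesic from $x$ to $y$,
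\[
\tau_t(x,z)\,\tau_t(z,y)\le\tau_t(x,y)\le C\,\tau_t(x,z)\,\tau_t(z,y).
\]
\end{maintheorem}

The lower bound is the FKG inequality. For the upper bound, we show that open paths rarely avoid a large ball, by a variant of the barrier estimate in \cite[Lemma 2.6]{Go}, and combine this with a decoupling of half-spaces which does not change the parameter. For (RI), the decoupling comes from Ancona's inequality for $G$. For (GFF), it comes from hypercontractivity, which was used on trees in \cite{Sz2,AC,CL}. An induction on the length of open paths then carries the estimates across $t_c$. This leads to our main result.

\begin{maintheorem}\label{thm:B}
For each of the two models and every $t\in(t_1,t_c)$, the set $\omega_t$ almost surely has infinitely many infinite clusters. Moreover, there is $c(t)>0$ such that $\tau_t(x,y)\le e^{-c(t)d(x,y)}$ for all $x,y\in\Gamma$.
\end{maintheorem}

No planarity, large girth or small spectral radius is assumed. For example, the theorem applies to every Cayley graph of a cocompact lattice in real hyperbolic space of dimension at least two, and of an infinite hyperbolic group with property (T). As an application of the same estimates, we determine the critical behaviour of the vacant set. Here $\asymp$ means that the ratio of the two sides is bounded away from zero and infinity.

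\begin{maintheorem}\label{thm:C}
For the vacant set of random interlacements, as $\eps\downarrow0$ and $n\to\infty$,
\[
\chi(t_c+\eps)\asymp\eps^{-1},\qquad \theta(t_c-\eps)\asymp\eps,\qquad \Pp_{t_c}(|K|\ge n)\asymp n^{-1/2},
\]
and the probability at $t_c$ that $K$ contains a vertex at distance $n$ from $e$ is $\asymp n^{-1}$.
\end{maintheorem}

These are the exponents of a critical branching process. They follow from \cite{Te} if the Cayley graph is a tree, but that argument does not apply in the presence of cycles. To pass from one exponent to another, we use the relative entropy method of Dewan and Muirhead (\cite{DM}) in the form given to it by Hutchcroft (\cite{H2}). The version which is needed here is proved in the appendix.

\section{The two models and their two-point function}\label{sec:models}

Let $D$ be the degree of the Cayley graph and $d$ its metric. Set $|x|:=d(e,x)$, $S_n:=\{x:|x|=n\}$ and $B(z,R):=\{x:d(x,z)\le R\}$. For $U\subset\Gamma$, let $\partial U$ be the set of vertices outside $U$ with a neighbour in $U$. The group $\Gamma$ is nonamenable, so that by Kesten's theorem the transition operator $P$ of the simple random walk has norm $\varrho<1$ on $\ell^2(\Gamma)$. Hence $G=\sum_{n\ge0}P^n$ satisfies
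\begin{equation}\label{eq:G}
\tfrac12\|f\|_2^2\le\langle f,Gf\rangle\le(1-\varrho)^{-1}\|f\|_2^2 .
\end{equation}
For a finite set $F$ and $a\in F$, let $e_F(a)$ be the probability that the walk started at $a$ never returns to $F$, and let $\capa(F):=\sum_{a\in F}e_F(a)$. By decomposing at the last visit, the probability of hitting $F$ from $x$ is $\sum_aG(x,a)e_F(a)$. In particular $\langle \mathbf 1_F,Ge_F\rangle=|F|$ and $\langle e_F,Ge_F\rangle=\capa(F)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cap}
(1-\varrho)|F|\le\capa(F)\le|F| .
\end{equation}

We recall the construction of random interlacements from \cite{Te}. There is a $\Gamma$-invariant measure $\nu$ on doubly infinite transient trajectories modulo time shift with the following property. The trajectories which enter a finite set $F$ for the first time at $a$ have mass $e_F(a)$, and from that time on they are distributed as a simple random walk. Take a Poisson process of labelled trajectories with intensity $\nu\otimes dt$, the labels being positive. Then $\omega_t$ is the set of vertices which are not visited by a trajectory with label at most $t$.

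In both models, the law of $\omega_t$ is invariant and ergodic under $\Gamma$, and the probability of an event depending on finitely many vertices is continuous in $t$. Increasing events are positively correlated, by \cite{Te} for (RI) and by \cite{Pi} for (GFF). By \eqref{eq:cap} and \eqref{eq:G}, the probability that $F$ is open at a level $t>0$ is at most $e^{-(1-\varrho)t|F|}$ for (RI) and at most $e^{-(1-\varrho)t^2|F|/2}$ for (GFF). Counting paths, we see that $\chi(t)<\infty$ for large $t$. On the other hand, an invariant site percolation on a nonamenable Cayley graph whose density is sufficiently close to one has infinite clusters with positive probability (\cite[Theorem 1.1]{BLPS}). Hence $t_c$ is an interior point of the range of parameters.

We fix a compact interval of parameters $I=[t_-,t_+]$ such that $t_-<t_c$ and $\chi$ is finite at some interior point of $I$. The endpoint $t_+$ may be taken arbitrarily large. Unless stated otherwise, parameters belong to $I$, and $c,C$ are positive constants which depend only on the graph, the model and $I$. Positive correlation gives
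\begin{equation}\label{eq:fkg}
\tau_t(x,z)\tau_t(z,y)\le\tau_t(x,y),\qquad \tau_t(x,y')\le C\tau_t(x,y)\quad\text{if }d(y,y')=1 .
\end{equation}

Let $(x\cdot y)_z:=\frac12(d(x,z)+d(y,z)-d(x,y))$ be the Gromov product. We use the following standard consequences of hyperbolicity (see \cite{GH}, and \cite[Proposition 5.16]{Va} for the last one). There are $\delta\in\mathbb N$ and $\alpha>0$ such that:
\begin{itemize}
\item[(H1)] $(x\cdot y)_z\ge\min\{(x\cdot a)_z,(a\cdot y)_z\}-\delta$ for all $a,x,y,z$.
\item[(H2)] The distance from $z$ to any geodesic from $x$ to $y$ is at most $(x\cdot y)_z+\delta$.
\item[(H3)] Any $x_1,x_2,x_3$ have a centre, that is, a vertex $z$ with $(x_i\cdot x_j)_z\le\delta$ for $i\ne j$.
\item[(H4)] There is a metric $\rho$ on $\Gamma$ with $\frac12e^{-\alpha(a\cdot b)_e}\le\rho(a,b)\le e^{-\alpha(a\cdot b)_e}$ for $a\ne b$.
\end{itemize}
Our analysis is organised around the growth of $\Sigma_n(t):=\sum_{x\in S_n}\tau_t(e,x)$. The following argument is the one used for the Green function in \cite[Lemma 2.5]{Go}.

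\begin{lemma}\label{lem:growth}
The limit $\kappa(t):=\lim_n\frac1n\log\Sigma_n(t)$ exists, and $\kappa$ is non-increasing and lower semicontinuous on $I$. There is $C_0$ such that $\Sigma_n(t)\le C_0e^{\kappa(t)n}$ for all $n\ge0$ and $t\in I$.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.4]{Go}, there is $r\in\mathbb N$ such that for any $x\in S_n$ and $y\in S_m$ one can find $a$ with $|a|\le r$ and $|xay|\ge n+m$. For $g=xay$ we have $(e\cdot g)_x\le r$ and $|x|=n$. By (H2), each $g$ therefore arises from a bounded number of pairs $(x,y)$. Moreover, \eqref{eq:fkg} gives $\tau_t(e,g)\ge c\,\tau_t(e,x)\tau_t(e,y)$ and $\Sigma_{k+1}\le C\Sigma_k$. Hence
\[
\Sigma_n\Sigma_m\le C\sum_{j=0}^r\Sigma_{n+m+j}\le C_0\Sigma_{n+m}
\]
for some $C_0\ge1$. By Fekete's lemma, $\kappa$ exists and equals $\sup_{n\ge1}\frac1n\log(\Sigma_n/C_0)$. Finally, $t\mapsto\tau_t(e,x)$ is an increasing limit of continuous functions, as one sees by restricting paths to large balls. So $\Sigma_n$ and $\kappa$ are lower semicontinuous.
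\end{proof}

Since $\kappa\le0$ wherever $\chi$ is finite, we may define
\begin{equation}\label{eq:t0}
t_0:=\min\{t\in I:\kappa(t)\le0\},\qquad t_1:=\min\{t\in I:\kappa(t)\le\alpha/2\},\qquad J:=[t_1,t_+],
\end{equation}
and we have $t_1\le t_0<t_+$. We prove the Ancona inequality on $J$ in Section \ref{sec:ancona}, and show that $t_1<t_0=t_c$ in Section \ref{sec:phase}.

\section{Half-spaces and decoupling}

Fix an integer $L\ge2\delta+3$ with $2\varrho^{L-1}/(1-\varrho)\le1/2$. For $x,z\in\Gamma$ and $k\ge1$, define the half-space
\[
U_k=U_k(x,z):=\{a\in\Gamma:(a\cdot x)_z\ge kL\}.
\]
It contains $x$ if $kL\le d(x,z)$ and is empty otherwise, and its elements are at distance at least $kL$ from $z$. Since $a\mapsto(a\cdot x)_z$ is $1$-Lipschitz, $d(U_{k+1},U_k^c)>L$. For each pair $x,z$ we fix a geodesic from $z$ to $x$, and denote by $z_k$ its vertex at distance $\min\{kL,d(x,z)\}$ from $z$.

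\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(i)] If $(x\cdot y)_z\le\delta$, then $y\notin U_1(x,z)$, and the sets $U_1(x,z)$ and $U_1(y,z)$ are disjoint and not adjacent.
\item[(ii)] If $(a\cdot x)_z\le kL$ and $(b\cdot x)_z>kL+\delta$, then $(a\cdot b)_{z_k}\le3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (i) holds since $\delta<L$. If a vertex of $U_1(x,z)$ were within distance one of $U_1(y,z)$, then (H1) would give $(x\cdot y)_z\ge L-1-\delta>\delta$. In (ii), we have $kL\le d(x,z)$, so that $w:=z_k$ satisfies $(w\cdot x)_z=d(w,z)=kL$. By (H1),
\[
(a\cdot b)_z\le(a\cdot x)_z+\delta,\qquad(a\cdot w)_z\ge(a\cdot x)_z-\delta,\qquad(b\cdot w)_z\ge kL-\delta .
\]
It remains to insert these bounds into the identity $(a\cdot b)_w=d(w,z)+(a\cdot b)_z-(a\cdot w)_z-(b\cdot w)_z$.
\end{proof}

The events which we have to decouple are exponentially unlikely, so that additive errors would be useless. For (RI), the error is a bounded factor.

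\begin{lemma}\label{lem:RI}
Consider {\rm(RI)}, and let $k\ge2$. If $E$ and $H$ are increasing events which depend only on $U_k(x,z)$ and on $U_{k-1}(x,z)^c$, respectively, then $\Pp_t(E\cap H)\le C\,\Pp_t(E)\Pp_t(H)$.
\end{lemma}

\begin{proof}
We may assume that $U_k\ne\emptyset$. Ancona's inequality (\cite{An}, see also \cite[Section 27]{Wo}) states that $G(a,b)\le CG(a,w)G(w,b)$ if $w$ is within bounded distance of a geodesic from $a$ to $b$. By Lemma \ref{lem:geometry} and (H2), it applies to $a\notin U_{k-1}$, $b\in U_k$ and $w=z_{k-1}$. Let $X\subset U_{k-1}^c$ and $Y\subset U_k$ be finite. Distinguishing which of the two sets is visited first, we see that the trajectories which meet both have mass at most
\[
2\sum_{a\in X,\,b\in Y}e_X(a)G(a,b)e_Y(b)\le 2C\Big(\sum_{a\in X}G(w,a)e_X(a)\Big)\Big(\sum_{b\in Y}G(w,b)e_Y(b)\Big)\le2C,
\]
as both brackets are hitting probabilities. By monotone convergence, the same bound holds for the set $\mathcal T$ of trajectories which meet both $U_{k-1}^c$ and $U_k$. So the event $N$ that no trajectory in $\mathcal T$ has a label at most $t$ has probability at least $c$.

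Let $E'$ and $H'$ be the events that $E$ and $H$ occur after the trajectories in $\mathcal T$ have been deleted. Then $E'$, $H'$ and $N$ depend on disjoint sets of trajectories and are independent. Moreover, $E\subset E'$ and $E'\cap N\subset E$, and likewise for $H$. Hence
$\Pp_t(E\cap H)\le\Pp_t(E')\Pp_t(H')\le\Pp_t(N)^{-2}\Pp_t(E)\Pp_t(H)$.
\end{proof}

For (GFF), let $\cF(U):=\sigma(\varphi_a:a\in U)$. Recall the Markov property, which holds for finite and infinite sets $U$. Given $\cF(U^c)$, the field on $U$ is Gaussian. Its covariance is the Green function of the walk killed on leaving $U$, and its mean at $a$ is $\sum_{b\in\partial U}h(a,b)\varphi_b$, where $h(a,b)$ is the probability that the walk from $a$ first leaves $U$ at $b$.

\begin{lemma}\label{lem:GFF}
Consider {\rm(GFF)}. If $d(X,Y)\ge L-1$ and $F\in L^2$ is $\cF(Y)$-measurable, then $\|\E(F\mid\cF(X))\|_4\le\|F\|_2$.
\end{lemma}

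\begin{proof}
Let $f$ and $g$ be finitely supported in $X$ and $Y$. Then $\langle f,P^ng\rangle=0$ for $n<L-1$. Hence, by \eqref{eq:G} and the choice of $L$,
\[
|\langle f,Gg\rangle|\le\frac{\varrho^{L-1}}{1-\varrho}\|f\|_2\|g\|_2\le\tfrac12\langle f,Gf\rangle^{1/2}\langle g,Gg\rangle^{1/2}.
\]
So the orthogonal projection from the Gaussian space generated by $\varphi|_Y$ to the one generated by $\varphi|_X$ has norm at most $1/2$. The conditional expectation is the second quantisation of this projection. By Nelson's theorem, the second quantisation of an operator of norm at most $3^{-1/2}$ is a contraction from $L^2$ to $L^4$ (see \cite[Chapters 4 and 5]{Ja}).
\end{proof}

\section{Ancona inequalities for the two-point function}\label{sec:ancona}

The induction in Section \ref{sec:phase} requires a version of the inequality for paths of bounded length. For $0\le\ell\le\infty$, write $x\con_\ell y$ if $x$ and $y$ are joined by an open path with at most $\ell$ edges, and set $\tau^\ell_t(x,y):=\Pp_t(x\con_\ell y)$.

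\begin{defn}
Let $A\ge1$, and let $W:\Gamma\times\Gamma\to(0,\infty)$ be symmetric and $\Gamma$-invariant. The triple $(t,\ell,W)$ is called $A$-admissible if $\tau_t^\ell\le W$, if $W(x,y')\le AW(x,y)$ whenever $d(y,y')=1$, and if $\sum_{x\in S_n}W(e,x)\le Ae^{\alpha n/2}$ for all $n\geq 0$.
\end{defn}

Until the end of the proof of Theorem \ref{thm:ancona}, we fix an $A$-admissible triple and allow constants to depend on $A$, but not on $t$, $\ell$ or $W$. Note that $W(x,x)\ge\Pp_t(x\text{ is open})\ge c$. We begin with the estimate for paths which go around a ball.

\begin{lemma}\label{lem:around}
Let $w\in\Gamma$ and $R\ge0$. With probability at least $1-Ce^{-\alpha R/2}$, there is no open path of length at most $\ell$ outside $B(w,R)$ whose endpoints $a,b$ satisfy $(a\cdot b)_w\le3\delta$.
\end{lemma}

\begin{proof}
We may assume that $w=e$ and $R\ge3\delta$. Suppose that $a_0,\dots,a_m$ is such a path, chosen to be self-avoiding. Then $a_0\ne a_m$, and (H4) gives $\rho(a_0,a_m)\ge3r$ for $r:=e^{-3\alpha\delta}/6$. Let $X$ and $Y$ be the sets of vertices of the path at $\rho$-distance less than $r$ from $a_0$ and from $a_m$. An edge at a vertex $a$ has $\rho$-length at most $e^{-\alpha(|a|-1)}$, and the path has to leave both $\rho$-balls. Therefore
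\[
\sum_{a\in X}e^{-\alpha|a|}\ge re^{-\alpha},\qquad\sum_{b\in Y}e^{-\alpha|b|}\ge re^{-\alpha}.
\]
For $a\in X$ and $b\in Y$ we have $\rho(a,b)>r$, and hence $(a\cdot b)_e\le r':=\alpha^{-1}\log(1/r)$. So the existence of the path implies that $V\ge r^2e^{-2\alpha}$, where
\[
V:=\sum_{|a|,|b|>R,\ (a\cdot b)_e\le r'}e^{-\alpha(|a|+|b|)}\,\mathbf 1_{\{a\con_\ell b\}} .
\]
We sort the terms according to $g=a^{-1}b$. Then $2R-2r'\le|g|\le|a|+|b|$ and $(e\cdot g)_{a^{-1}}\le r'$. By (H2), each $g$ arises from at most $C(|g|+1)$ pairs. Thus
\[
\E_tV\le C\sum_{n\ge\max\{0,2R-2r'\}}(n+1)e^{-\alpha n}\sum_{g\in S_n}W(e,g)\le Ce^{-\alpha R/2},
\]
and the assertion follows from Markov's inequality.
\end{proof}

Next, we associate two families of increasing events to a pair $x,z$. If $kL\le d(x,z)$, the \emph{exit event} $E_k=E_k(x,z)$ is the event that an open path of length at most $\ell$ inside $U_k$ joins $x$ to a neighbour of $U_k^c$. Otherwise, $E_k$ is the sure event. Then $E_k$ depends only on $U_k$, and by stopping paths at their first exit we obtain
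\begin{equation}\label{eq:exit}
E_k\subset E_{k+1},\qquad\{x\con_\ell y\}\subset E_k\quad\text{for }y\notin U_k .
\end{equation}
If $(k+3)L\le d(x,z)$, the \emph{crossing event} $\cC_k^R=\cC^R_k(x,z)$ is the event that an open path of length at most $\ell$ inside $U_k\setminus U_{k+2}$ joins a neighbour of $U_{k+2}$ to a neighbour of $U_k^c$ without meeting $B(z_{k+1},R)$. By Lemma \ref{lem:geometry}, the Gromov product of its endpoints at $z_{k+1}$ is at most $3\delta$. Hence
\begin{equation}\label{eq:crossing}
\Pp_t(\cC^R_k)\le Ce^{-\alpha R/2}.
\end{equation}
The following proposition is the main estimate of the article. It bounds the probability of leaving a half-space by the weight of a single vertex, and it does so for several half-spaces at once.

\begin{proposition}\label{prop:main}
Let $m\le3$ and $k\ge2$, and assume that $(x_i\cdot x_j)_z\le\delta$ for $1\le i<j\le m$. Let $X$ be the complement of $\bigcup_iU_{k-1}(x_i,z)$. Let $H$ be an increasing event depending only on $X$ in the case {\rm(RI)}, and any event in $\cF(X)$ in the case {\rm(GFF)}. Then, with a constant which also depends on $k$,
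\[
\Pp_t\Big(H\cap\bigcap_{i=1}^mE_k(x_i,z)\Big)\le C_k\,\Pp_t(H)^{1/4}\prod_{i=1}^mW(x_i,z).
\]
\end{proposition}

\begin{proof}
We first introduce a quantity which controls the decoupling of one exit event (Step 1), then bound it by $W$ (Step 2), and finally treat several half-spaces (Step 3).

\medskip\noindent\textsc{Step 1. The size of an exit event.} Fix $x$ and $z$. For $j\ge2$, set $Q_j:=\Pp_t(E_j)$ in the case (RI), and
\[
F_j:=\Pp_t(E_j\mid\cF(U_{j-1}^c)),\qquad Q_j:=\|F_j\|_4
\]
in the case (GFF). If $H'$ is increasing and depends only on $U_{j-1}^c$, then
\begin{equation}\label{eq:Q1}
\Pp_t(E_j\cap H')\le C\,Q_j\,\Pp_t(H')^{3/4},
\end{equation}
by Lemma \ref{lem:RI} and by H\"older's inequality, respectively. We claim that also
\begin{equation}\label{eq:Q2}
Q_j\le\Pp_t(E_{j+1})^{1/3}\,Q_{j+1}^{2/3}.
\end{equation}
For (RI), this follows from $E_j\subset E_{j+1}$. For (GFF), the same inclusion gives $F_j\le\E(F_{j+1}\mid\cF(U_{j-1}^c))$. By the Markov property, $F_{j+1}$ is $\cF(\partial U_j)$-measurable, and $d(\partial U_j,U_{j-1}^c)\ge L-1$. So Lemma \ref{lem:GFF} and H\"older's inequality give
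\[
\|F_j\|_4\le\|F_{j+1}\|_2\le\|F_{j+1}\|_1^{1/3}\|F_{j+1}\|_4^{2/3},
\]
which is \eqref{eq:Q2}.

\medskip\noindent\textsc{Step 2. Absorbing the crossings.} Set $W_j:=W(x,z_j)$, so that $A^{-L}\le W_{j+1}/W_j\le A^L$. Let
\[
N:=\sup_{j\ge2}Q_j/W_j,\qquad N':=\sup_{j\ge2}\Pp_t(E_j)/W_j .
\]
Both are finite, since $Q_j\le1$ and $W_j$ takes finitely many values. By \eqref{eq:Q2}, $N\le A^LN'^{1/3}N^{2/3}$, that is, $N\le A^{3L}N'$.

If $(j+3)L>d(x,z)$, then $d(x,z_j)\le3L$, so that $W_j\ge c$ and $\Pp_t(E_j)\le CW_j$. Otherwise, consider a path which realises $E_j$. Its part after the last visit to $U_{j+2}$ either meets $B(z_{j+1},R)$ or realises $\cC_j^R$. Therefore
\[
E_j\subset\big(E_{j+3}\cap\cC_j^R\big)\cup\bigcup_{a\in B(z_{j+1},R)}\{x\con_\ell a\}.
\]
The event $\cC^R_j$ depends only on $U_{j+2}^c$. So \eqref{eq:crossing}, \eqref{eq:Q1} and admissibility show that
\[
N'\le Ce^{-3\alpha R/8}N+C_R,
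\]
where $C_R$ depends on $R$ and $C$ does not. Choose $R$ such that $A^{3L}Ce^{-3\alpha R/8}\le1/2$. Then $N\le2A^{3L}C_R$, and hence
\begin{equation}\label{eq:carleson}
\Pp_t(E_k)\le Q_k\le C_kW(x,z).
\end{equation}

\medskip\noindent\textsc{Step 3. Several half-spaces.} By Lemma \ref{lem:geometry}, the sets $U_{k-1}(x_i,z)$ are pairwise disjoint and not adjacent. For (RI), we split off the events $E_k(x_i,z)$ one at a time by Lemma \ref{lem:RI} and apply \eqref{eq:carleson}. For (GFF), the Markov property shows that these events are independent given $\cF(X)$, and that their conditional probabilities are the functions $F_k^{(i)}$ associated with the pairs $x_i,z$. Hence the probability in question is
\[
\E\Big(\mathbf 1_H\prod_iF_k^{(i)}\Big)\le\Pp_t(H)^{1/4}\prod_i\|F_k^{(i)}\|_4,
\]
and we conclude by \eqref{eq:carleson} again.
\end{proof}

\begin{theorem}\label{thm:ancona}
For every $A$ there is $C$ such that the following holds for all $A$-admissible triples $(t,\ell,W)$.
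\begin{enumerate}
\item[(i)] \textbf{Ancona inequality.} If $z$ lies on a geodesic from $x$ to $y$, then $\tau^\ell_t(x,y)\le C\,W(x,z)W(z,y)$.
\item[(ii)] \textbf{Three-point inequality.} If $\ell=\infty$ and $z$ is a centre of $x_1,x_2,x_3$, then
\[
\Pp_t(x_1\con x_2\con x_3)\le C\,W(x_1,z)W(x_2,z)W(x_3,z).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:geometry} and \eqref{eq:exit}, the event in (i) implies $E_2(x,z)\cap E_2(y,z)$, and the event in (ii) implies $\bigcap_iE_2(x_i,z)$. Apply Proposition \ref{prop:main}, with $H$ the sure event.
\end{proof}

Part (ii) replaces the tree-graph inequality of Aizenman and Newman (\cite{AN}). By \eqref{eq:fkg} and Lemma \ref{lem:growth}, there is a single $A$ for which $(t,\infty,\tau_t)$ is $A$-admissible for all $t\in J$. This has the following consequences.

\begin{corollary}\label{cor:J}
Let $t\in J$, and let $z$ lie on a geodesic from $x$ to $y$. Then
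\begin{enumerate}
\item[(i)] $\tau_t(x,y)\le C\tau_t(x,z)\tau_t(z,y)$, and $ce^{\kappa(t)n}\le\Sigma_n(t)\le Ce^{\kappa(t)n}$ for all $n\ge0$;
\item[(ii)] $\Pp_t(x\con y\text{ outside }B(z,R))\le Ce^{-\alpha R/8}\,\tau_t(x,y)$ for all $R\ge0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first inequality is Theorem \ref{thm:ancona}. It gives $\Sigma_{n+m}\le C\Sigma_n\Sigma_m$, and Fekete's lemma gives the lower bound on $\Sigma_n$. The upper bound is in Lemma \ref{lem:growth}. In (ii), we may assume that $4L\le R<d(x,z)$. An open path from $x$ to $y$ then has to cross $U_1(x,z)\setminus U_3(x,z)$. If it avoids $B(z,R)$, then $\cC_1^{R-2L}(x,z)\cap E_4(x,z)\cap E_4(y,z)$ occurs. The assertion follows from Proposition \ref{prop:main} with $k=4$, \eqref{eq:crossing} and \eqref{eq:fkg}.
\end{proof}

\section{The phase of non-uniqueness}\label{sec:phase}

By part (ii) of Corollary \ref{cor:J}, a connection from $x$ to $y$ can typically be destroyed at a number of places proportional to $d(x,y)$. We first turn this into a bound on the dependence of $\tau_t$ on $t$.

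\begin{proposition}\label{prop:derivative}
For $s<t$ in $J$, we have $\tau_t(x,y)\le e^{-c(t-s)d(x,y)}\tau_s(x,y)$. In particular, $\kappa(t)\le\kappa(s)-c(t-s)$.
\end{proposition}

\begin{proof}
Fix $x,y$ and a geodesic $\gamma$ between them, and write $n=d(x,y)$ and $\tau_t=\tau_t(x,y)$. As $\log\tau_t$ is non-increasing, $\log\tau_t-\log\tau_s$ is at most the integral of its almost everywhere defined derivative. So it suffices to prove that, for $t\in J$,
\begin{equation}\label{eq:dini}
\liminf_{\eps\downarrow0}\ (\tau_t-\tau_{t+\eps})/\eps\ge cn\tau_t .
\end{equation}
Let $\mathcal Z$ be the set of $z\in\gamma$ such that $x$ and $y$ are not connected in $\omega_t\setminus B(z,R)$. By Corollary \ref{cor:J}, we can fix $R\in\mathbb N$, independent of $x,y$ and $t$, such that
\begin{equation}\label{eq:cut}
\Pp_t(x\con y,\ z\in\mathcal Z)\ge\tfrac34\tau_t\qquad\text{for all }z\in\gamma .
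\end{equation}

\medskip\noindent\textsc{The case (RI).} A simple random walk started at $z$ covers $B(z,R)$ with probability at least $c$. Considering the first entrance to $\mathcal Z$ and using \eqref{eq:cap}, we see that the trajectories which cover $B(z,R)$ for some $z\in\mathcal Z$ have mass at least $c|\mathcal Z|$. The trajectories with labels in $(t,t+\eps]$ are independent of $\omega_t$. Hence
\[
\tau_t-\tau_{t+\eps}\ge\E_t\big(\mathbf 1_{\{x\con y\}}(1-e^{-c\eps|\mathcal Z|})\big),
\]
and \eqref{eq:dini} follows from \eqref{eq:cut}.

\medskip\noindent\textsc{The case (GFF).} Let $z\in\gamma$, $B:=B(z,R)$ and $H:=\{\max_{\partial B}|\varphi|>M\}$. Apply Proposition \ref{prop:main} to $x,y$ and $H$, with $k$ such that $(k-1)L>R+1$. In view of \eqref{eq:exit} and \eqref{eq:fkg}, we obtain $\Pp_t(\{x\con y\}\cap H)\le\tau_t/4$ if $M$ is a sufficiently large constant. Let $\cA_z\in\cF(B^c)$ be the event that $H$ does not occur, and that $x$ and $y$ are connected in $\omega_t\cup B$ but not in $\omega_t\setminus B$. By \eqref{eq:cut}, $\Pp_t(\cA_z)\ge\tau_t/2$.

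Let $\mathcal P_v$ be the event that $\varphi_v\in[t,t+\eps)$ and that $x$ and $y$ are connected in $\omega_t$ but not in $\omega_t\setminus\{v\}$. On $\cA_z$, close all vertices of $B$ and reopen them one by one. This produces a configuration in $B$ and an open vertex $v\in B$ such that $x$ and $y$ are connected, but not without $v$. Given $\cF(B^c)$, the vector $\varphi|_B$ is Gaussian with a fixed non-degenerate covariance, and on $\cA_z$ its mean is bounded by $M$. So for $\eps\le1$, with conditional probability at least $c\eps$, this configuration occurs and $\varphi_v<t+\eps$. It follows that $\sum_{v\in B}\Pp(\mathcal P_v)\ge c\eps\tau_t$.

Now sum over $z\in\gamma$. Each $v$ belongs to at most $2R+1$ of the balls, and $\Pp(\mathcal P_v\cap\mathcal P_{v'})=O(\eps^2)$ for $v\ne v'$. On $\mathcal P_v$, the vertices $x$ and $y$ are not connected in $\omega_{t+\eps}$. Hence $\tau_t-\tau_{t+\eps}\ge c\eps n\tau_t-O(\eps^2)$, where the error term may depend on $n$. This proves \eqref{eq:dini}.
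\end{proof}

We are now able to identify the parameter $t_0$ from \eqref{eq:t0} and to show that $J$ extends beyond it.

\begin{theorem}\label{thm:critical}
We have $t_1<t_0=t_c$ and $\kappa(t_c)=0$. Moreover, $\theta(t)\ge c(t_c-t)$ for $t\in[t_1,t_c]$.
\end{theorem}

\begin{proof}
We show that there is no percolation at $t_0$ (Step 1), deduce that $\kappa$ does not jump at $t_0$ (Step 2), and then prove percolation below $t_0$ (Step 3).

\medskip\noindent\textsc{Step 1. No percolation at $t_0$.} By Lemma \ref{lem:growth} and Proposition \ref{prop:derivative},
\begin{equation}\label{eq:chi}
\chi(t)\le C_0\sum_{n\ge0}e^{-c(t-t_0)n}\le\frac{C}{t-t_0}\qquad\text{for }t\in(t_0,t_+].
\end{equation}
For such $t$, Lemma \ref{lem:entropy} in the appendix and Markov's inequality give
\begin{equation}\label{eq:tailchi}
\Pp_{t_0}(|K|\ge m)\le\big(2/m+C(t-t_0)^2\big)\chi(t).
\end{equation}
Taking $t=t_0+m^{-1/2}$ for large $m$, we obtain
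\begin{equation}\label{eq:tail}
\Pp_{t_0}(|K|\ge m)\le Cm^{-1/2}.
\end{equation}
In particular $\theta(t_0)=0$, and hence $t_0>t_-$. Furthermore,
\[
\tau_t(e,x)\le\Pp_t(e\con x\text{ in }B(e,n))+\Pp_t(K\cap S_n\ne\emptyset),
\]
and both terms are continuous in $t$. Letting first $t\uparrow t_0$ and then $n\to\infty$, we see that $\tau_t(e,x)\to\tau_{t_0}(e,x)$ as $t\uparrow t_0$, for each $x$.

\medskip\noindent\textsc{Step 2. Induction on the length of paths.} Fix $\eta\in(0,\alpha/2]$. For $m\in\mathbb N$, consider
\[
W(x,y):=2\,\tau_{t_0}(x,y)\exp\big(\eta\max\{d(x,y)-m,0\}\big).
\]
By \eqref{eq:fkg} and since $\Sigma_n(t_0)\le C_0$, there is $C_1\ge1$, independent of $m$, such that $W(x,y')\le C_1W(x,y)$ for $d(y,y')=1$ and $\sum_{x\in S_n}W(e,x)\le C_1e^{\alpha n/2}$. We apply Theorem \ref{thm:ancona} to $DC_1W$. It provides $C_2$, independent of $m$, $t$ and $\ell$, such that
\begin{equation}\label{eq:improve}
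\tau^\ell_t\le DC_1W\quad\Longrightarrow\quad\tau^\ell_t(x,y)\le C_2W(x,z)W(z,y)
\end{equation}
whenever $z$ lies on a geodesic from $x$ to $y$. Now choose $m$ with $2C_2e^{-\eta m}\le1$. By Step 1, there is $t\in(t_-,t_0)$ such that
\begin{equation}\label{eq:short}
\tau_t(x,y)\le2\tau_{t_0}(x,y)\le W(x,y)\qquad\text{whenever }d(x,y)<2m .
\end{equation}

We claim that $\tau_t^\ell\le W$ for all finite $\ell$. For $\ell=0$, this follows from \eqref{eq:short}. Assume that it holds for $\ell$. For $x\ne y$, removing the last edge of a path gives
\[
\tau_t^{\ell+1}(x,y)\le\sum_{d(y',y)=1}\tau^\ell_t(x,y')\le DC_1W(x,y),
\]
and for $x=y$ the same bound holds by \eqref{eq:short}. So \eqref{eq:improve} applies to $\ell+1$. If $d(x,y)\ge2m$, choose $z$ on a geodesic at distance at least $m$ from both $x$ and $y$. Then, by \eqref{eq:fkg},
\[
\tau_t^{\ell+1}(x,y)\le C_2W(x,z)W(z,y)\le2C_2e^{-\eta m}W(x,y)\le W(x,y).
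\]
Together with \eqref{eq:short}, this proves the claim.

Letting $\ell\to\infty$, we obtain $\tau_t\le W$ and hence $\kappa(t)\le\kappa(t_0)+\eta\le\alpha/2$. Thus $t_1\le t<t_0$. Also $\kappa(t)>0$ by the definition of $t_0$, so that $\kappa(t_0)>-\eta$. As $\eta$ is arbitrary, $\kappa(t_0)=0$.

\medskip\noindent\textsc{Step 3. Percolation below $t_0$.} Let $t\in[t_1,t_0]$, $\kappa=\kappa(t)\in[0,\alpha/2]$ and $Z_n:=|K\cap S_n|$. Let $x\in S_n$ and $y\in S_k$, and let $z\in S_j$ be a centre of $e,x,y$. Then $n-j\le d(z,x)\le n-j+2\delta$, and similarly for $y$. Summing the three-point inequality and using Corollary \ref{cor:J}, we obtain
\begin{equation}\label{eq:moments}
\E_tZ_n\ge ce^{\kappa n},\qquad\E_t(Z_nZ_k)\le C\sum_{j=0}^{\min\{n,k\}+2\delta}e^{\kappa(n+k-j)} .
\end{equation}
If $t<t_0$, then $\kappa\ge c(t_0-t)$ by Proposition \ref{prop:derivative}. So, for all $n$,
\[
\Pp_t(Z_n>0)\ge\frac{(\E_tZ_n)^2}{\E_tZ_n^2}\ge c(1-e^{-\kappa})\ge c(t_0-t).
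\]
Hence $\theta(t)\ge c(t_0-t)$. As $\theta(t_0)=0$, it follows that $t_c=t_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The number $t_1$ does not change if $t_+$ is increased. So Theorem \ref{thm:A} follows from \eqref{eq:fkg}, Corollary \ref{cor:J} and Theorem \ref{thm:critical}. Now let $t\in(t_1,t_c)$. Proposition \ref{prop:derivative} with $s=t_1$ gives $\tau_t(x,y)\le e^{-c(t-t_1)d(x,y)}$. By ergodicity, the number $\mathcal N$ of infinite clusters is almost surely constant, and $\mathcal N\ge1$ as $\theta(t)>0$. If $\mathcal N$ were finite, the Cauchy--Schwarz inequality would give, for each finite set $F$,
\[
\frac1{|F|^2}\sum_{x,y\in F}\tau_t(x,y)\ge\frac{\theta(t)^2}{\mathcal N}.
\]
However, the left-hand side tends to zero as $|F|\to\infty$, since $\tau_t(x,y)\to0$ as $d(x,y)\to\infty$. Hence $\mathcal N=\infty$.
\end{proof}

\section{An application to the critical exponents of the vacant set}

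In this section, we consider (RI) and use the events of Section \ref{sec:ancona} with $\ell=\infty$ and $W=\tau_t$. Recall that $Z_n=|K\cap S_n|$, and set $\pi(n):=\Pp_{t_c}(Z_n>0)$. The upper bound on $\pi$ requires one more estimate.

\begin{lemma}\label{lem:arm}
For all sufficiently large $n$ and all $t\in[t_c,t_+]$,
\[
\Pp_t(Z_{4n}>0)\le e^{-n}+Ce^{\kappa(t)n}\pi(n).
\]
\end{lemma}

\begin{proof}
Let $n\ge8L$ and $q:=\lfloor n/(4L)\rfloor$. For each $y\in S_{4n}$, fix a geodesic from $e$ to $y$, and let $y_i$ be its vertex with $|y_i|=n+4Li$, for $1\le i\le q$. We claim that
\[
U_1(e,y_i)\subset U_4(e,y_j)\qquad\text{for }i<j .
\]
Indeed, $a\in U_k(e,z)$ is equivalent to $(a\cdot z)_e\le|z|-kL$. If $(a\cdot y_i)_e\le|y_i|-L$, then (H1) and $(y_i\cdot y_j)_e=|y_i|$ imply that $(a\cdot y_j)_e\le|y_i|-L+\delta\le|y_j|-4L$.

The event $\cC^R_1(e,y_j)$ depends only on $U_1(e,y_j)\setminus U_3(e,y_j)$. So Lemma \ref{lem:RI} allows us to split it off from the corresponding events with smaller index. By \eqref{eq:crossing}, any given $r$ of these events occur together with probability at most $(Ce^{-\alpha R/2})^r$. Let $\mathcal B$ be the event that, for some $y\in S_{4n}$, at least $q/2$ of them occur. Since $q\ge n/(8L)$, we can fix $R$ independently of $n$ such that
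\[
\Pp_t(\mathcal B)\le D^{4n}\,2^q\,(Ce^{-\alpha R/2})^{q/2}\le e^{-n}.
\]

Assume that $n\ge R+2L$. Let $H(z)$ be the event that an open path in $U_3(e,z)^c$ joins some $a\in B(z,R+2L)$ to a vertex at distance $n$ from $a$. Then $\Pp_t(H(z))\le C\pi(n)$. By Lemma \ref{lem:RI} and \eqref{eq:carleson},
\[
\Pp_t(E_4(e,z)\cap H(z))\le C\tau_t(e,z)\pi(n).
\]
Suppose that an open path joins $e$ to $y\in S_{4n}$ and that $\cC_1^R(e,z)$ fails for $z=y_i$. After its last visit to $U_3(e,z)$, the path has to leave $U_1(e,z)$, and therefore meets $B(z,R+2L)$. As $d(z,y)\ge2n$, the event $E_4(e,z)\cap H(z)$ occurs. On $\{Z_{4n}>0\}\setminus\mathcal B$, this happens for at least $q/2$ vertices $z$. Hence
\[
\Pp_t(Z_{4n}>0)\le e^{-n}+\frac{C}{q}\sum_{i=1}^q\Sigma_{n+4Li}(t)\,\pi(n),
\]
and the assertion follows from Lemma \ref{lem:growth}, as $\kappa(t)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
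We begin with the volume, from which the estimates for $\chi$ and $\theta$ follow, and treat the radius last.

\medskip\noindent\textsc{Step 1. The volume.} The upper bound is \eqref{eq:tail}. Set $f(u):=\E_{t_c}\min\{|K|,u\}$ for $u\ge1$, so that $f(u)\le C\sqrt u$. By \eqref{eq:moments} with $\kappa=0$, the variable $Y:=Z_1+\dots+Z_n$ satisfies $\E_{t_c}Y\ge c_3n$ and $\E_{t_c}Y^2\le C_3n^3$. For $u=2C_3n^2/c_3$, it follows that
\[
f(u)\ge\E_{t_c}(Y-Y^2/u)\ge c_3n/2 .
\]
By monotonicity, $f(u)\ge c\sqrt u$ for all $u\ge1$. Now $f(Mm)\le f(m)+Mm\,\Pp_{t_c}(|K|\ge m)$. Taking for $M$ a large constant, we obtain $\Pp_{t_c}(|K|\ge m)\ge cm^{-1/2}$.

\medskip\noindent\textsc{Step 2. The functions $\chi$ and $\theta$.} The upper bound on $\chi$ is \eqref{eq:chi}, and the lower bound on $\theta$ is part of Theorem \ref{thm:critical}. Let $m:=\lceil\eps^{-2}\rceil$. By Step 1 and \eqref{eq:tailchi}, $c\eps\le C\eps^2\chi(t_c+\eps)$, which is the lower bound on $\chi$. By Lemma \ref{lem:entropy},
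\[
\theta(t_c-\eps)\le\Pp_{t_c-\eps}(|K|\ge m)\le2\,\Pp_{t_c}(|K|\ge m)+C\eps^2f(m)\le C\eps .
\]

\medskip\noindent\textsc{Step 3. The radius.} By \eqref{eq:moments}, $\pi(n)\ge(\E_{t_c}Z_n)^2/\E_{t_c}Z_n^2\ge c/n$. For the upper bound, we use a recursion between scales, in the manner of Kozma and Nachmias (\cite{KN}). Let $t=t_c+M/n$, where $M$ is a constant and $n$ is large. Then $\kappa(t)\le-cM/n$ by Proposition \ref{prop:derivative}. Lemma \ref{lem:entropy} applies to the event $\{Z_{4n}>0\}$ with $m=|B(e,4n)|$. Together with Lemma \ref{lem:arm} and \eqref{eq:chi}, it gives
\[
\pi(4n)\le2\,\Pp_t(Z_{4n}>0)+C(M/n)^2\chi(t)\le2e^{-n}+Ce^{-cM}\pi(n)+CM/n .
\]
Choose $M$ with $Ce^{-cM}\le1/8$. Then $4n\,\pi(4n)\le\frac12n\,\pi(n)+C'$ for all $n$ larger than or equal to some $n_0$. So $n\pi(n)$ is bounded along the sequence $4^jn_0$, and by monotonicity of $\pi$ it is bounded for all $n$.
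\end{proof}

\section{Appendix: Exploration and relative entropy}

For Bernoulli percolation, the following comparison is due to Hutchcroft (\cite{H2}), who adapted the method of \cite{DM}. We check that it holds for our two models. Its proof is independent of the previous sections, apart from the definitions in Section \ref{sec:models}.

\begin{lemma}\label{lem:entropy}
Let $s,t\in I$ and $m\in\mathbb N$. If the event $\cA$ is determined by $K$ and contains $\{|K|\ge m\}$, then
\[
\Pp_s(\cA)\le2\,\Pp_t(\cA)+C(s-t)^2\,\E_t\min\{|K|,m\}.
\]
\end{lemma}

\begin{proof}
Fix an enumeration of $\Gamma$. We examine vertices $v_1=e,v_2,\dots$, where $v_j$ is the first unexamined neighbour of the open vertices found so far. We stop when $m$ open vertices have been found or no such neighbour is left. The outcome determines whether $\cA$ occurs. The number of steps is at most $1+D\min\{|K|,m\}$, so that its expectation under $\Pp_t$ is at most $C\,\E_t\min\{|K|,m\}$. We now specify which data are revealed at each step. In both models, the rule which decides from these data whether $v_j$ is open does not depend on the parameter.

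For (RI), at step $j$ we reveal the trajectories with label at most $t$ which visit $v_j$ but none of $v_1,\dots,v_{j-1}$, without their labels. Given the past, they form a Poisson process with intensity $t\nu_j$, where $\nu_j$ is a restriction of $\nu$ with mass at most $\capa(\{v_j\})\le1$. The relative entropy of this law with respect to the one for the parameter $s$ is at most $t\log(t/s)-t+s\le(t-s)^2/s$.

For (GFF), at step $j$ we reveal $\psi_j:=\varphi_{v_j}-t$. Given the past, this variable is Gaussian. Its variance is at least one and does not depend on $t$. Its mean is $\sum_{i<j}h_i\psi_i-t(1-\sum_{i<j}h_i)$, where $h_i$ is the probability that the walk from $v_j$ first hits $\{v_1,\dots,v_{j-1}\}$ at $v_i$. So the relative entropy of this step is at most $(t-s)^2/2$.

By the chain rule, the law of all revealed data under $\Pp_t$ has relative entropy at most $C(s-t)^2\E_t\min\{|K|,m\}$ with respect to their law under $\Pp_s$. Relative entropy does not increase under the map to $\mathbf 1_{\cA}$, and for probability vectors it satisfies $\sum_ip_i\log(p_i/q_i)\ge\sum_i(\sqrt{p_i}-\sqrt{q_i})^2$. Therefore
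\[
\big(\Pp_s(\cA)^{1/2}-\Pp_t(\cA)^{1/2}\big)^2\le C(s-t)^2\,\E_t\min\{|K|,m\},
\]
which implies the assertion.
\end{proof}

\end{document}
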